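\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}

\title{Real Tori in Mirror Calabi-Yau Manifolds\\ and Exceptional Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $Y$ be a Calabi-Yau manifold with an antiholomorphic involution. Joyce and Karigiannis observed that the SYZ conjecture would yield compact $G_2$-manifolds from threefolds whose real locus consists of fibres of the torus fibration. Majewski proposed an analogous construction of $\Spin(7)$-manifolds. We obtain such manifolds without assuming the SYZ conjecture. To every perfect graph on $n+1\geq4$ vertices, one of which is marked, we attach real Calabi-Yau $n$-folds whose real locus is a pair of tori, and we prove that the Ricci-flat metric is arbitrarily close to flat on them. The gluing theorems of these authors then give simply connected compact manifolds with holonomy $G_2$ for $n=3$ and $\Spin(7)$ for $n=4$. We compute their Betti numbers. Complementary graphs give mirror pairs in the numerical sense of Shatashvili and Vafa.
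\end{abstract}

\section{Introduction}

Let $Y$ be a compact Ricci-flat K\"ahler $n$-fold with holonomy $\SU(n)$, and let $\sigma$ be an antiholomorphic isometric involution with non-empty fixed locus $L$. If $n=3$, the quotient of $Y\times S^1$ by $(\sigma,-1)$ is a $G_2$-orbifold. Joyce and Karigiannis (\cite{JK}) proved that it can be resolved to a torsion-free $G_2$-manifold if $L$ carries a nowhere vanishing harmonic $1$-form. If $n=4$, the quotient $Y/\sigma$ is a $\Spin(7)$-orbifold, and the resolution theorem of Majewski (\cite{Maj}) requires a nowhere vanishing harmonic self-dual $2$-form on $L$. Both conditions are hard to check, because they involve the metric given by Yau's theorem.

In \cite[\S7]{JK} it is proposed to take $Y$ close to a large complex structure limit and to arrange that $L$ is a union of smooth fibres of the SYZ fibration. A metric form of the SYZ conjecture (\cite[Conjecture 7.5]{JK}) then predicts that $L$ is a union of almost flat tori, and these carry the required forms. Can this prediction be proved for some family? The general metric SYZ theorem of Li (\cite{Li26}) does not answer the question, since it describes the metric on a region of almost full volume, whereas the position of $L$ is prescribed by $\sigma$.

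For threefolds, harmonic $1$-forms on real loci were studied numerically in \cite{DPQB}. The first unconditional examples are due to Chiu, Platt and Spicer (\cite{CPS}). They collapse the fibres of a $K3$ fibration, so that $L$ fibres over a circle, and they correct the pull-back of a $1$-form on that circle. For fourfolds, Joyce's construction (\cite[Chapter 15]{Joy}) starts from an orbifold on which $\sigma$ fixes finitely many points. To our knowledge, no manifold with holonomy $\Spin(7)$ has been obtained so far from the real locus of a smooth fourfold with holonomy $\SU(4)$.

In Section \ref{SEC:METRIC} we prove the prediction for a class of toric hypersurfaces which exists in every dimension $n\geq3$ and is closed under Batyrev's duality (Theorem \ref{THM:FLAT}). The real locus consists of two tori, and no non-zero harmonic form on either of them, of any degree, has a zero. The class is indexed by perfect graphs. It contains the anticanonical hypersurfaces of $(\P^1)^{n+1}$ and their mirrors. We describe it in Sections \ref{SEC:TORIC}, \ref{SEC:CHOICE} and \ref{SEC:REAL}.

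The analytic scheme is the one introduced by Li (\cite{Li22}): one builds a model potential, compares it with the true one by pluripotential theory, and applies Savin's theorem. Usually the model comes from a real Monge-Amp\`ere equation on the boundary of a polytope (see \cite{AH}). Here each hypersurface is a crepant resolution of a hypersurface in $(\P^1)^{n+1}$. For K\"ahler classes close to the pull-back of $\mathcal{O}(1,\dots,1)$, a single explicit flat model works for all of them.

In Section \ref{SEC:HOL} we deduce the existence of simply connected compact manifolds with holonomy $G_2$ (Theorem \ref{THM:G2}) and $\Spin(7)$ (Theorem \ref{THM:SPIN}), and we express their Betti numbers in terms of the graph. The second of these theorems uses the gluing theorem of the preprint \cite{Maj}; nothing else in the paper depends on it.

\section{Symmetric Resolutions Attached to Perfect Graphs}
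\label{SEC:TORIC}

Fix $n\geq3$ and a perfect graph $\Gamma$ with vertices $0,\dots,n$. The vertex $0$ is the marked one, and $\Gamma^c$ is the complementary graph. Let $\A$ be the set of vectors in $\{0,\pm1\}^{n+1}$ whose support contains no edge of $\Gamma$, and let $\Delta=\Delta_\Gamma$ be its convex hull. The polyhedral characterization of perfect graphs (\cite{Chv}) gives
$$\Delta_\Gamma=\Big\{m\in\R^{n+1}\ :\ \sum_{i\in C}|m_i|\leq1\mbox{ for every clique }C\mbox{ of }\Gamma\Big\}.$$
Thus $\Delta$ is reflexive, its set of lattice points is $\A$, and its dual is $\Delta^o=\Delta_{\Gamma^c}$ (see \cite{KOS}). The graph without edges gives the hypercube, and the complete graph gives the cross-polytope.

\begin{lem}
\label{LEM:FAN}
There is a smooth projective fan $\Sigma$, invariant under all sign changes of the coordinates, which refines both the fan of orthants and the fan over the faces of $\Delta^o$, and whose rays are generated by the non-zero lattice points of $\Delta^o$.
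\end{lem}

\begin{proof}
Let $Q=\Delta^o\cap\R^{n+1}_{\geq0}$. Its vertices are the indicator vectors of the cliques of $\Gamma$, the empty one included. Each facet of $Q$ is defined by an integral linear form taking only the values $0$ and $1$ on the vertices. Hence every pulling triangulation of $Q$ is unimodular (\cite{OH}). Take one in which the origin is pulled first. The cones over its simplices form a smooth fan supported on the positive orthant. This fan arises by star subdivisions from the cones over the facets of $Q$ not containing $0$, so it has a strictly convex integral piecewise linear function $g$.

Let $\Sigma$ be the union of its images under the sign changes. For a large integer $K$, the function $g(|v_0|,\dots,|v_n|)+K\sum|v_i|$ is strictly convex on $\Sigma$.
\end{proof}

Call $X$ the toric variety of $\Sigma$, $T=(\C^*)^{n+1}$ its torus and $\pi:X\to(\P^1)^{n+1}$ the natural birational morphism. The proof also provides a lattice polytope $P$, invariant under sign changes, which defines a projective embedding of $X$. If $\Gamma$ is the complete graph on four vertices and the cliques are pulled in order of size, $\Sigma$ is the flag subdivision of Bini and Favale (\cite{BF}).

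Let $r_k$ be the number of vertices of $\Gamma$ that are non-adjacent to exactly $k$ other vertices, and set
\begin{equation}
\label{EQ:H}
h(\Gamma):=\sum_{C\neq\emptyset}2^{|C|}-(n+1)-2r_0+2r_1,
\end{equation}
where $C$ runs over the cliques of $\Gamma$.

\begin{lem}
\label{LEM:HODGE}
Let $Y\in|-K_X|$ be transverse to all torus orbits. Then $Y$ is a simply connected Calabi-Yau $n$-fold whose Ricci-flat K\"ahler metrics have holonomy $\SU(n)$. One has $h^{1,1}(Y)=h(\Gamma)$ and $h^{n-1,1}(Y)=h(\Gamma^c)$. If $n=4$, then $h^{2,1}(Y)=2r_2$.
\end{lem}

\begin{proof}
By \cite{Bat}, $Y$ is connected, $K_Y$ is trivial, $h^{q,0}(Y)=0$ for $0<q<n$, and there is an exact sequence
\begin{equation}
\label{EQ:PIC}
0\to\R^{n+1}\to\R^{\mathcal D}\to H^2(Y,\R)\to0.
\end{equation}
Here $\mathcal D$ is the set of components of $Y\setminus T$, and the first map sends $m$ to the divisor of $x^m$. For a ray generator $v$, let $\Theta_v$ be the face of $\Delta$ on which $\langle m,v\rangle=-1$, and write $l^*(\Theta_v)$ for the number of its relative interior lattice points. The divisor $D_v\cap Y$ is empty if $\Theta_v$ is a point, has $1+l^*(\Theta_v)$ components if $\Theta_v$ is an edge, and is irreducible otherwise.

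If the support of $v$ has at least two elements and contains $i$, the function $-v_im_i$ has range $[0,1]$ on $\Theta_v$. So $\dim\Theta_v\geq1$ and $l^*(\Theta_v)=0$. If $v=\pm e_i$, then $\Theta_v$ is a translate of $\Delta_{\Gamma'}$, where $\Gamma'$ is induced on the non-neighbours of $i$. Its dimension is the number of these non-neighbours, and it has one interior lattice point. This gives $h^{1,1}(Y)=h(\Gamma)$, and Batyrev's duality gives $h^{n-1,1}(Y)$. For $n=4$, the number $h^{2,1}(Y)$ is the sum of $l^*(\Theta_v)$ over the $v$ with $\dim\Theta_v=2$ (\cite{BD}), which is $2r_2$.

By \cite{BK}, $\pi_1(Y)$ is the quotient of $\Z^{n+1}$ by the span of the $v$ such that $D_v$ meets $Y$. The only missing vectors are the $\pm e_i$ with $i$ adjacent to all other vertices. Consider such an $i$. If $\Gamma$ is not complete, choose $j$ having a non-neighbour and write $e_i=(e_i+e_j)-e_j$. If $\Gamma$ is complete, write $e_i=(e_i+e_j+e_k)-(e_j+e_k)$. Hence $\pi_1(Y)=1$. The holonomy is then determined by the decomposition theorem.
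\end{proof}

\section{Choosing the Hypersurface}
\label{SEC:CHOICE}

Let $\iota(m_0,m_1,\dots,m_n)=(m_0,-m_1,\dots,-m_n)$. Since $\iota$ preserves $\Sigma$, the formula
$$\sigma(x_0,x_1,\dots,x_n)=(\bar x_0,1/\bar x_1,\dots,1/\bar x_n)$$
defines an antiholomorphic involution of $X$. We consider the Laurent polynomials
\begin{equation}
\label{EQ:F}
F_t=\sum_{m\in\A}a_mt^{k(m)}x^m=1-t\sum_{i=0}^n\Big(x_i+\frac1{x_i}\Big)+t^{n+2}\sum_{m\in\A'}a_mx^m,
\end{equation}
where $\A'=\A\setminus\{0,\pm e_0,\dots,\pm e_n\}$. The coefficients $a_m$, $m\in\A'$, are subject to two conditions:
\begin{itemize}
\item[(a)] $a_{\iota m}=\bar a_m$;
\item[(b)] if $\emptyset\neq S\subset\A$ contains no pair $\{e_i,-e_i\}$, then $\sum_{m\in S}a_mx^m$ has no singular zero in $T$.
\end{itemize}
Such coefficients exist. For $S$ as in (b), the set $S\setminus\A'$ is affinely independent. Hence a general polynomial with support $S$ can be given the prescribed coefficients on $S\setminus\A'$ by a translation in $T$ and a scalar. By Bertini's theorem, (b) holds on a dense Zariski open subset of $\C^{\A'}$, and this subset meets the real form defined by (a). We fix the $a_m$ from now on.

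For a face $\Theta$ of $\Delta$, possibly $\Delta$ itself, let $F_{t,\Theta}$ be the part of $F_t$ supported on $\Theta$ and put $M_{t,\Theta}(x)=\max_{m\in\Theta\cap\A}|t^{k(m)}x^m|$.

\begin{lem}
\label{LEM:REG}
There is $c>0$ such that, for every face $\Theta$, every small $t\in\C^*$ and every $x\in T$,
$$|F_{t,\Theta}(x)|+\sum_i|x_i\partial_iF_{t,\Theta}(x)|\geq c\,M_{t,\Theta}(x).$$
\end{lem}

\begin{proof}
Otherwise there are a face $\Theta$ and a sequence of pairs $(t,x)$ with $t\to0$ along which the left hand side, divided by $M=M_{t,\Theta}(x)$, tends to $0$. We may assume that $t^{k(m)}x^m/M$ has a limit $b_m$ for each $m\in\Theta\cap\A$. The set $S=\{m:b_m\neq0\}$ is not empty. If $\Theta$ contains $e_i$ and $-e_i$, then it contains $0$, so $M\geq1$ and $b_{e_i}b_{-e_i}=\lim t^2/M^2=0$. Thus $S$ is as in (b).

For $m\in S$, the numbers $k(m)\log|t|+\langle m,\log|x|\rangle-\log M$ are bounded. Dividing by $\log|t|$, we see that $k|_S$ is a limit of restrictions of affine functions, so it is such a restriction. Therefore $(t^{k(m)}x^m/M)_{m\in S}$ lies in the closed subtorus $\{(sy^m)_{m\in S}:s\in\C^*,\,y\in T\}$ of $(\C^*)^S$. It follows that $b_m=sy^m$ on $S$ for some $s$ and $y$. Then $y$ is a singular zero of $\sum_{m\in S}a_mx^m$, contrary to (b).
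\end{proof}

Let $Y_t\in|-K_X|$ be the hypersurface defined by $F_t$. By the lemma, for small $t\neq0$ it is transverse to all orbits, so Lemma \ref{LEM:HODGE} applies. For real $t$, condition (a) gives $F_t\circ\sigma=\bar F_t$, so $\sigma$ acts on $Y_t$.

\section{The Real Locus and the Volume Form}
\label{SEC:REAL}

In what follows $t$ is small and positive. We put
$$\lambda=-\log t,\qquad\delta=\lambda^{-1/2},\qquad\xi_j=\lambda^{-1}\log|x_j|.$$
Note that both $\delta$ and $t^\delta$ tend to $0$ with $t$. Fix $i$ and assume that $|\xi_j|<1-\delta$ for all $j\neq i$. As a Laurent polynomial in $x_i$,
$$F_t=(1+O(t^\delta))-t(1+O(t))x_i-t(1+O(t))x_i^{-1}.$$
There are exactly two roots, and they satisfy
\begin{equation}
\label{EQ:ROOTS}
tx_i^{\pm1}=1+O(t^\delta),\qquad x_i\partial_iF_t=\mp1+O(t^\delta).
\end{equation}
Their graphs are open subsets $U_i^\pm$ of $Y_t$, which we call the {\it charts}. The $2(n+1)$ charts are pairwise disjoint and correspond to the facets of the cube $[-1,1]^{n+1}$. On $U_i^\pm$ we use the coordinates $z_j=\lambda^{-1}\log x_j$, $j\neq i$. Their real parts are the $\xi_j$, and their imaginary parts are defined modulo $2\pi/\lambda$.

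\begin{lem}
\label{LEM:REAL}
The fixed locus of $\sigma$ in $Y_t$ is the union of the two $n$-tori $L^\pm=U_0^\pm\cap\{|x_1|=\dots=|x_n|=1\}$.
\end{lem}

\begin{proof}
If $p$ is fixed, then $\pi(p)$ has $|x_j|=1$ for all $j\geq1$. Its coordinate $x_0\in\P^1$ is one of the two roots in (\ref{EQ:ROOTS}). So $\pi(p)\in T$, and $p\in L^+\cup L^-$. Conversely, on $L^+\cup L^-$ the map $\sigma$ preserves $x_1,\dots,x_n$ and $|x_0|$. Since the two roots have different moduli, it fixes each of them.
\end{proof}

The holomorphic volume form of $Y_t$ is the residue
\begin{equation}
\label{EQ:OMEGA}
\Omega_t=\pm\frac{1}{x_i\partial_iF_t}\bigwedge_{j\neq i}d\log x_j.
\end{equation}
Let $\mu$ be the probability measure proportional to $\Omega_t\wedge\bar\Omega_t$. On each chart, let $\nu$ be the Haar measure $\prod_{j\neq i}d\log|x_j|\,d\arg x_j$ divided by $2(n+1)(4\pi\lambda)^n$. The union $U$ of the charts has $\nu(U)=(1-\delta)^n$.

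\begin{lem}
\label{LEM:MASS}
As $t\to0$, one has $\mu(Y_t\setminus U)\to0$, and $\mu=(1+o(1))\nu$ uniformly on $U$.
\end{lem}

\begin{proof}
Normalize the measure $|\Omega_t|^2$ so that $\bigwedge d\log x_j$ gives the Haar measure. By (\ref{EQ:ROOTS}), it is $1+o(1)$ times the Haar measure on $U$. It remains to show that $Y_t\setminus U$ has mass $o(\lambda^n)$.

By Lemma \ref{LEM:REG}, $Y_t\cap T$ is covered by the $n+1$ sets $Y^i$ on which $|x_i\partial_iF_t|\geq cM_{t,\Delta}/(n+1)$. The projection forgetting $x_i$ is at most two-to-one on $Y^i$. It maps $Y^i\setminus U$ into the region where $R:=\max_{j\neq i}|\xi_j|\geq1-\delta$. Moreover, $M_{t,\Delta}\geq\max(1,e^{\lambda(R-1)})$. So the mass of $Y^i\setminus U$ is at most
$$C\lambda^n\int_{\{\xi\in\R^n:\,R\geq1-\delta\}}\min\big(1,e^{-2\lambda(R-1)}\big)\,d\xi=O\big(\lambda^n(\delta+\lambda^{-1})\big).$$
This proves the claim.
\end{proof}

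\section{The Ricci-Flat Metric along the Real Locus}
\label{SEC:METRIC}

Consider the smooth forms on $X$ which are given on $T$ by
$$\omega_0=\ddb\sum_{i=0}^n\log(|x_i|+|x_i|^{-1}),\qquad\omega_P=\ddb\log\sum_{m\in P\cap\Z^{n+1}}|x^m|^2.$$
The first is the pull-back of the product Fubini-Study form, with area $2\pi$ on each $\P^1$. The second is K\"ahler. For $0<\varepsilon\leq1$, set
$$\eta=\lambda^{-1}(\omega_0+\varepsilon\omega_P)|_{Y_t},\qquad V=\int_{Y_t}\eta^n.$$
Let $\omega=\eta+\ddb\varphi$, with $\sup\varphi=0$, be the Ricci-flat K\"ahler form in the class of $\eta$. Thus $\omega^n=V\mu$. Call $g_{t,\varepsilon}$ its metric. Since $\sigma^*\eta=-\eta$, uniqueness gives $\sigma^*\omega=-\omega$, so $\sigma$ is an isometry.

In this section, limits and the symbol $o(\cdot)$ refer to $(t,\varepsilon)\to(0,0)$, and constants do not depend on $t$ or $\varepsilon$. We need three known results.

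\begin{itemize}
\item[(A)] (Li, \cite[Theorem 1.3]{Li24}.) Take a polarized algebraic family of Calabi-Yau manifolds over a punctured curve, with a fixed Fubini-Study form $\omega_{FS}$. There are $\alpha,A>0$ such that $\int e^{-\alpha u}d\mu\leq A$ for all small $t$ and all $\lambda^{-1}\omega_{FS}$-plurisubharmonic functions $u$ on the fibre with $\sup u=0$.
\item[(B)] (Ko\l odziej's estimate, see \cite[Theorem 3.1]{Li24}.) Let $\eta$ be a K\"ahler form of volume $V$ on a compact $n$-fold. Suppose that a probability measure $\mu'$ satisfies $\int e^{-\alpha u}d\mu'\leq A$ for all $\eta$-plurisubharmonic $u$ with $\sup u=0$. If a K\"ahler potential $\rho$ solves $(\eta+\ddb\rho)^n=V\mu'$ with $\sup\rho=0$, then $|\rho|\leq C(n,\alpha,A)$.
\item[(C)] (Savin, \cite{Sav}, together with Schauder estimates.) Let $q(z)=\frac12|\re z|^2$. If smooth strictly plurisubharmonic functions on a ball in $\C^n$ have the same complex Hessian determinant as $q$ and converge uniformly to $q$, then they converge in $C^\infty$ on compact subsets.
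\end{itemize}

We apply (A) to the family $Y_t$ with $\omega_{FS}=\omega_0+\omega_P$, which comes from a Segre embedding of $X$. Since $\eta\leq\lambda^{-1}\omega_{FS}$, the inequality holds for all $\eta$-plurisubharmonic functions, with constants independent of $\varepsilon$. By (B), $\varphi$ is uniformly bounded.

\subsection{A Model Metric}

Choose a smooth even convex function $\chi$ on $\R$, depending on $\delta$, such that $\chi(s)=s^2/2$ for $|s|\leq1-\delta$ and $\chi'(s)=1$ for $s\geq2$. The function
$$\psi=\sum_{i=0}^n\Big(\chi(\xi_i)-\lambda^{-1}\log(|x_i|+|x_i|^{-1})\Big)$$
extends smoothly to $(\P^1)^{n+1}$, and $|\psi|\leq B$ for a constant $B$. Our model is the K\"ahler form on $Y_t$
$$\omega'=\eta+\ddb\psi=\ddb\sum_{i=0}^n\chi(\xi_i)+\varepsilon\lambda^{-1}\omega_P.$$
On $U_i^\pm$ it dominates the flat form
$$\beta=\ddb q=\frac{\sqrt{-1}}{4}\sum_{j\neq i}dz_j\wedge d\bar z_j.$$
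One computes $\beta^n=V_0\,\nu$, where $V_0=2(n+1)\,n!\,(2\pi/\lambda)^n$. On the other hand, $\pi_*Y_t$ has multidegree $(2,\dots,2)$, so $\int_{Y_t}(\lambda^{-1}\omega_0)^n=V_0$ and $V=(1+O(\varepsilon))V_0$.

The two probability measures $\omega'^n/V$ and $\omega^n/V=\mu$ therefore both dominate $(1-o(1))\nu$, whose mass tends to $1$. Hence their difference tends to $0$ in total variation. The function $v=\varphi-\psi$ is uniformly bounded, and integration by parts gives
\begin{equation}
\label{EQ:ENERGY}
\begin{split}
\int_{Y_t}\ii\partial v\wedge\bar\partial v\wedge\omega'^{\,n-1}
&\leq\sum_{k=0}^{n-1}\int_{Y_t}\ii\partial v\wedge\bar\partial v\wedge\omega^k\wedge\omega'^{\,n-1-k}\\
&=\int_{Y_t}v\,(\omega'^n-\omega^n)=o(\lambda^{-n}).
\end{split}
\end{equation}

\subsection{Comparing the Potentials}

\begin{lem}
\label{LEM:L2}
There are real numbers $\kappa=\kappa(t,\varepsilon)$ such that $\int_U|v-\kappa|^2d\nu\to0$.
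\end{lem}

\begin{proof}
From (\ref{EQ:ENERGY}) and $\omega'\geq\beta$ we get $\int_U|\nabla v|^2d\nu\to0$, where the gradient is taken in the coordinates $z$. In these coordinates a chart is the product of a cube of side at most $2$ and a flat torus of side $2\pi/\lambda$. Its Poincar\'e constant is bounded. So, if $\kappa_i^\pm$ is the mean of $v$ on $U_i^\pm$, then
\begin{equation}
\label{EQ:POINCARE}
\int_{U_i^\pm}|v-\kappa_i^\pm|^2d\nu\to0.
\end{equation}
It suffices to show that the means attached to adjacent facets of the cube differ by $o(1)$. We treat $\kappa_i^+$ and $\kappa_j^+$, with $i\neq j$. The other signs are handled by inverting coordinates.

Let $x'$ denote the $n-1$ remaining coordinates, restricted to the region $T'$ where all their $|\xi_k|$ are less than $1/2$. Let $y=tx_j$ vary in the plane domain
$$D=\{t^{1/4}<|y|<2,\ |1-y|>t^{1/4}\}.$$
Then $F_t=(1-y+O(t^{1/2}))-t(1+O(t))x_i-t(1+O(t))x_i^{-1}$. The larger root $x_i$ is holomorphic in $(y,x')$. At this root, both $tx_i$ and $-x_i\partial_iF_t$ are of the form $(1-y)(1+O(t^{1/4}))$. In this way $D\times T'$ embeds in $Y_t$, and by (\ref{EQ:OMEGA})
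\begin{equation}
\label{EQ:PANTS}
\Omega_t=\pm(1+o(1))\frac{dy}{y(1-y)}\wedge\bigwedge_{k\neq i,j}d\log x_k.
\end{equation}

For $p\in\{0,1\}$, consider the annulus $D_p=\{t^{1/5}<|y-p|<t^{1/6}\}$. Then $D_0\times T'\subset U_i^+$ and $D_1\times T'\subset U_j^+$. Let $m_p(x')$ be the mean of $v(\cdot,x')$ on $D_p$ for the measure $d\log|y-p|\,d\arg(y-p)$. By (\ref{EQ:PANTS}) and Lemma \ref{LEM:MASS}, the normalized product of this measure with the Haar measure of $T'$ is at most $C\nu$. By (\ref{EQ:POINCARE}), the means of $m_0$ and $m_1$ over $T'$ are therefore $\kappa_i^++o(1)$ and $\kappa_j^++o(1)$.

Let $E(x')$ be the Dirichlet integral of $v(\cdot,x')$ on $D$. For $t^{1/5}<r<1/4$, the Cauchy-Schwarz inequality shows that the means of $v(\cdot,x')$ on the circles $|y-p|=r$ and $|y-p|=1/4$ differ by at most $C(\lambda E)^{1/2}$. The means on the two circles of radius $1/4$ differ by at most $CE^{1/2}$, by the Poincar\'e and trace inequalities on a fixed connected domain. Hence
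$$|m_0(x')-m_1(x')|^2\leq C\lambda E(x').$$
On $D\times T'$ we have $\omega'\geq\beta':=\frac{\sqrt{-1}}4\sum_{k\neq i,j}dz_k\wedge d\bar z_k$, and $\int_{T'}\beta'^{\,n-1}$ is a constant times $\lambda^{1-n}$. By (\ref{EQ:ENERGY}), the mean of $E$ over $T'$ is $o(\lambda^{-1})$. It follows that $\kappa_i^+-\kappa_j^+\to0$.
\end{proof}

We subtract $\kappa$ from $\varphi$, and hence from $v$. By Lemmas \ref{LEM:MASS} and \ref{LEM:L2}, $v$ now tends to $0$ in $\mu$-measure. To get a pointwise bound we use an auxiliary Monge-Amp\`ere equation, as in \cite{GLZ}.

\begin{lem}
\label{LEM:LOWER}
One has $v\geq-o(1)$ uniformly on $Y_t$.
\end{lem}

\begin{proof}
Fix $s\in(0,1)$ and put $K=2s^{-n}$. If $t$ and $\varepsilon$ are small, the compact set $W=\{v\leq-s\}$ has $\mu(W)<K^{-2}$. Choose a smooth function $0\leq\tau\leq1$, equal to $1$ on $W$, with $\int\tau\,d\mu<K^{-2}$. Then $f=K\tau+1-K\int\tau\,d\mu$ is a smooth positive probability density, with $f\geq K$ on $W$ and $\|f\|_{L^2(\mu)}\leq2$. By the Cauchy-Schwarz inequality, $f\mu$ satisfies the hypothesis of (B) with constants $\alpha/2$ and $2\sqrt A$. Yau's theorem and (B) give a K\"ahler potential $\rho$ with
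$$(\eta+\ddb\rho)^n=Vf\mu,\qquad-C\leq\rho\leq0,$$
where $C$ is also independent of $s$.

Set $w=(1-s)\psi+s(\rho-B)-s$, so that $w\leq\psi-s$. Suppose that $\varphi-w$ has a negative minimum. A point where it is attained belongs to $W$. At that point
$$\omega\geq\eta+\ddb w\geq s(\eta+\ddb\rho),$$
so $\mu\geq s^nK\mu=2\mu$ there, which is absurd. Thus $\varphi\geq w$, and $v\geq-s(1+2B+C)$. Since $s$ is arbitrary, the lemma follows.
\end{proof}

We identify $L^\pm$ with $(\R/2\pi\Z)^n$ by means of the angles $\vartheta_j=\arg x_j$, $j\geq1$.

\begin{thm}
\label{THM:FLAT}
Let $\Gamma$ be a perfect graph on the vertices $0,\dots,n$, with $n\geq3$. As $(t,\varepsilon)\to(0,0)$,
$$2\lambda^2g_{t,\varepsilon}|_{L^\pm}\longrightarrow d\vartheta_1^2+\dots+d\vartheta_n^2\quad\mbox{ in }C^\infty.$$
In particular, for small $t$ and $\varepsilon$, every non-zero harmonic form on $L^+$ or on $L^-$ is nowhere vanishing.
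\end{thm}

\begin{proof}
We work on the ball $|z|<1/2$ in the universal cover of $U_0^\pm$. There $\omega=\ddb u$, where
$$u=q+v+\big(\chi(\xi_0)-\chi(1)\big)+\varepsilon\lambda^{-1}\log\sum_{m\in P\cap\Z^{n+1}}|x^m|^2.$$
The third term tends to $0$ uniformly by (\ref{EQ:ROOTS}), and the fourth is $O(\varepsilon)$. Lemma \ref{LEM:LOWER} gives $u\geq q-o(1)$. Lemma \ref{LEM:L2} and periodicity in the imaginary directions show that $u\to q$ in $L^2$ of the ball. Since $u$ is subharmonic, the mean value inequality on balls of a fixed small radius $r$ gives $u\leq q+Cr^2+o(1)$. Hence $u\to q$ uniformly on $|z|\leq1/3$.

By (\ref{EQ:ROOTS}), (\ref{EQ:OMEGA}), Lemma \ref{LEM:MASS} and $V/V_0\to1$, we have $\omega^n=|f|^2\beta^n$, with $f$ holomorphic and $f\to1$ uniformly. Replace $z_1$ by $\int_0^{z_1}f(s,z_2,\dots,z_n)\,ds$. This change of coordinates tends to the identity with all its derivatives on compact subsets. In the new coordinates, $u$ has the same Hessian determinant as $q$. By (C), $u\to q$ in $C^\infty$ on $|z|\leq1/4$, in either system of coordinates.

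The torus $L^\pm$ is given by $\re z=0$, and the ball $|z|\leq1/4$ contains a fundamental domain for it. The metric of $\beta$ is $\frac12\sum|dz_j|^2$, and $z_j=\ii\vartheta_j/\lambda$ on $L^\pm$. Passing from $z$ to $\vartheta$ only decreases the derivatives of the coefficients, so the first assertion follows.

Finally, let $\zeta_0$ be a form on the torus with constant coefficients and unit length. Its codifferential for the rescaled metric tends to $0$ in $C^\infty$. The first positive eigenvalue of the Hodge Laplacian stays bounded away from $0$, because the metrics converge and the kernel has constant dimension. By elliptic estimates, the harmonic representative of $[\zeta_0]$ tends to $\zeta_0$ in $C^0$, uniformly in $\zeta_0$. So it has no zero. Every non-zero harmonic form is a multiple of such a representative.
\end{proof}

\section{Mirror Pairs with Exceptional Holonomy}
\label{SEC:HOL}

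Fix $t$ and $\varepsilon$ small enough for Theorem \ref{THM:FLAT}, and write $Y=Y_t$ and $L=L^+\cup L^-$. We rescale $\Omega_t$ to a form $\Omega$ with the usual normalization relative to $\omega$ and with $\sigma^*\Omega=\bar\Omega$. Put $\gamma=1$ if the vertex $0$ has at least two non-neighbours in $\Gamma$, and $\gamma=0$ otherwise. As in \cite{BF}, we read off the invariant part of $H^2$ from the permutation of the toric divisors.

\begin{lem}
\label{LEM:INV}
The $\sigma$-invariant part of $H^2(Y,\R)$ has dimension $\frac12(h(\Gamma)-n+1)-\gamma$.
\end{lem}

\begin{proof}
The sequence (\ref{EQ:PIC}) is equivariant for $\iota$ on $\R^{n+1}$, the permutation induced by $\sigma$ on $\mathcal D$, and $-\sigma^*$ on $H^2$. The sign appears because $\sigma$ is antiholomorphic. The only rays fixed by $\iota$ are those of $\pm e_0$.

If $0$ has no non-neighbour, the corresponding divisors miss $Y$. If it has exactly one, say $j$, each of them cuts two components on $Y$. These are given by the roots of an equation $1=t^{n+1}(ax_j+\bar ax_j^{-1})$. The roots are not on the unit circle, so $\sigma$ exchanges the components. In the remaining case both divisors cut irreducible invariant divisors on $Y$. Thus $\sigma$ fixes $2\gamma$ elements of $\mathcal D$. The trace of $\iota$ is $1-n$, so the trace of $-\sigma^*$ on $H^2$ is $2\gamma+n-1$.
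\end{proof}

\subsection{The Group $G_2$}

We recall \cite[Theorem 1.1]{JK}. Let $O$ be the quotient of a compact torsion-free $G_2$-manifold by a non-trivial involution preserving the $G_2$-structure. Assume that the fixed locus $S$ is non-empty and carries a nowhere vanishing harmonic $1$-form. Then $O$ has a resolution $Z$ which admits torsion-free $G_2$-structures, with $\pi_1(Z)=\pi_1(O)$ and
\begin{equation}
\label{EQ:BETTI}
b^k(Z)=b^k(O)+b^{k-2}(S).
\end{equation}
The holonomy is $G_2$ if $\pi_1(O)$ is finite.

\begin{thm}
\label{THM:G2}
Let $\Gamma$ be any graph on four vertices, one of which is marked. Then $(Y\times S^1)/(\sigma,-1)$ has a simply connected compact resolution $Z$ which admits metrics with holonomy $G_2$, and
$$b^2(Z)=\frac{h(\Gamma)}2+3-\gamma,\qquad b^2(Z)+b^3(Z)=h(\Gamma)+h(\Gamma^c)+17.$$
\end{thm}

\begin{proof}
Every graph on four vertices is perfect. If $s$ is the coordinate on $S^1=\R/\Z$, the involution preserves the $G_2$-form $ds\wedge\omega+\re\Omega$. Its fixed locus $S$ consists of two copies of $L$, that is, of four $3$-tori. Theorem \ref{THM:FLAT} provides the required $1$-form.

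The orbifold $O$ is the quotient of the simply connected manifold $Y\times\R$ by an infinite dihedral group generated by two involutions with fixed points. Hence $O$ is simply connected (\cite{Arm}), and the holonomy of $Z$ is $G_2$.

Write $H^k_\pm$ for the eigenspaces of $\sigma^*$ on $H^k(Y,\R)$. Then $H^2(O)=H^2_+$ and $H^3(O)=H^3_+\oplus H^2_-$. Since $\sigma^*$ exchanges $H^{p,q}$ and $H^{q,p}$, we have $\dim H^3_+=h^{2,1}(Y)+1$. By (\ref{EQ:BETTI}), the resolution adds $4$ to $b^2$ and $12$ to $b^3$. The formulas now follow from Lemmas \ref{LEM:HODGE} and \ref{LEM:INV}.
\end{proof}

The eleven graphs give twelve pairs $(b^2,b^3)$, which are listed below. Here $K_r$, $P_r$ and $C_r$ are the complete graph, the path and the cycle on $r$ vertices. When two pairs appear, they correspond to $\gamma=1$ and $\gamma=0$, in this order.

\begin{center}
\begin{tabular}{c|cc|c|c}
$\Gamma$ & $h(\Gamma)$ & $h(\Gamma^c)$ & $(b^2,b^3)$ for $\Gamma$ & $(b^2,b^3)$ for $\Gamma^c$\\ \hline
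$K_4$ & 68 & 4 & $(37,52)$ & $(4,85)$\\
$K_4$ minus an edge & 40 & 8 & $(23,42)$ & $(6,59)$\\
$C_4$ & 28 & 12 & $(17,40)$ & $(8,49)$\\
$K_3\sqcup K_1$ & 30 & 14 & $(17,44),\ (18,43)$ & $(9,52),\ (10,51)$\\
$P_3\sqcup K_1$ & 14 & 30 & $(9,52),\ (10,51)$ & $(17,44),\ (18,43)$\\
$P_4$ & 20 & 20 & $(12,45),\ (13,44)$ & $(12,45),\ (13,44)$
\end{tabular}
\end{center}

\subsection{The Group $\Spin(7)$}

We use the case of isotropy group $\{\pm1\}$ of the two main theorems of \cite{Maj}. Let $O$ be a compact torsion-free $\Spin(7)$-orbifold whose singular set is a $4$-manifold $S$ with transverse model $\R^4/\{\pm1\}$. A nowhere vanishing harmonic self-dual $2$-form $\zeta$ on $S$ determines a complex structure on the normal bundle, and hence a resolution $Z$ of $O$ by a family of Eguchi-Hanson spaces. If the real cohomology of $Z$ is isomorphic to the Chen-Ruan cohomology of $O$ as a graded vector space, that is, if (\ref{EQ:BETTI}) holds, then $Z$ admits torsion-free $\Spin(7)$-structures.

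We also need two facts from \cite[Chapter 10]{Joy}. A compact torsion-free $\Spin(7)$-manifold satisfies $48\hat A=3\sign-e$, where $e$ is the Euler number. If it is simply connected, its holonomy is $\Spin(7)$ exactly when $\hat A=1$.

\begin{thm}
\label{THM:SPIN}
Let $\Gamma$ be a graph on five vertices other than $C_5$, with one vertex marked. Then $Y/\sigma$ has a simply connected compact resolution $Z$ which admits metrics with holonomy $\Spin(7)$. Setting $H=h(\Gamma)+h(\Gamma^c)$, one has
\begin{align*}
b^2(Z)&=\tfrac12(h(\Gamma)+1)-\gamma, & b^3(Z)&=2r_2+8,\\
b^4_-(Z)&=H+7-b^2(Z), & b^4_+(Z)&=b^4_-(Z)+H+24-2r_2.
\end{align*}
\end{thm}

\begin{proof}
The only imperfect graph on five vertices is $C_5$. The involution preserves the Cayley form $\frac12\omega^2+\re\Omega$. So $O=Y/\sigma$ is a torsion-free $\Spin(7)$-orbifold, singular along the two $4$-tori $L^\pm$. Each of them has $b^2_+=3$. We choose on each a non-zero harmonic self-dual form, and this has no zero by Theorem \ref{THM:FLAT}.

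By the proof of that theorem, this form and the $\Spin(7)$-structure are close, up to scale, to constant ones in the coordinates $z$ along $L^\pm$. The resulting complex structure on the normal bundle is therefore homotopic to a constant one. Thus $Z$ is obtained by replacing two copies of $T^4\times\C^2/\{\pm1\}$ with $T^4\times T^*\P^1$.

Let $E=L\times\P^1$ be the exceptional set. One has $H^*(Z,E)=H^*(O,L)$ and $H^k(E)=H^k(L)\oplus H^{k-2}(L)$. Every class in the second summand extends to $Z$: multiply the corresponding class of $L$ by the Thom class of $E$, which has degree $-2$ on $\P^1$. Comparing the exact sequences of the two pairs, we obtain (\ref{EQ:BETTI}). Hence $Z$ admits torsion-free $\Spin(7)$-structures.

The space $O$ is simply connected, because $Y$ is and $\sigma$ has fixed points. By van Kampen's theorem, so is $Z$. The tori have Euler number $0$ and self-intersection $0$. The Lefschetz formula and the $G$-signature theorem then give $e(O)=e(Y)/2$ and $\sign(O)=\sign(Y)/2$. The pieces that we remove and insert are products with $T^4$, so they have Euler number and signature $0$. By additivity, $Z$ and $O$ have the same Euler number and signature. Therefore $\hat A(Z)=\hat A(Y)/2=\chi(\mathcal O_Y)/2=1$, and the holonomy is $\Spin(7)$.

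The formulas for $b^2$ and $b^3$ follow from (\ref{EQ:BETTI}), Lemma \ref{LEM:INV} and $b^3(O)=h^{2,1}(Y)=2r_2$. For a Calabi-Yau fourfold one has $e(Y)=6(8+h^{1,1}+h^{3,1}-h^{2,1})$ (\cite{SVW}). So
$$e(Z)=3(8+H-2r_2),\qquad\sign(Z)=16+e(Z)/3=24+H-2r_2.$$
Together with $b^4=e(Z)-2-2b^2+2b^3$, this determines $b^4_\pm$.
\end{proof}

Here are some values, arranged in complementary pairs.

\begin{center}
\begin{tabular}{c|ccc|cccc}
$\Gamma$ & $h(\Gamma)$ & $r_2$ & $\gamma$ & $b^2$ & $b^3$ & $b^4_+$ & $b^4_-$\\ \hline
$K_5$ & 227 & 0 & 0 & 114 & 8 & 381 & 125\\
no edges & 5 & 0 & 1 & 2 & 8 & 493 & 237\\ \hline
$K_5$ minus an edge & 127 & 0 & 0 & 64 & 8 & 239 & 79\\
one edge & 9 & 0 & 1 & 4 & 8 & 299 & 139\\ \hline
$P_5^c$ & 41 & 3 & 1 & 20 & 14 & 129 & 49\\
$P_5$ & 21 & 3 & 1 & 10 & 14 & 139 & 59
\end{tabular}
\end{center}

\begin{remark}
Shatashvili and Vafa (\cite{SV}) predicted that mirror $G_2$-manifolds have the same $b^2+b^3$, and that mirror $\Spin(7)$-manifolds have the same $b^2+b^4_-$. By Theorems \ref{THM:G2} and \ref{THM:SPIN}, both equalities hold when $\Gamma$ is replaced by $\Gamma^c$, that is, when $Y$ is replaced by its Batyrev mirror, whatever the marked vertices. We use the word mirror only in this numerical sense. We have not determined which of the manifolds $Z$ are diffeomorphic to examples obtained by other constructions.
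\end{remark}

\begin{thebibliography}{DPQB}

\bibitem[AH]{AH} R. Andreasson, J. Hultgren, {\it Solvability of Monge-Amp\`ere equations and tropical affine structures on reflexive polytopes}, arXiv:2303.05276.

\bibitem[Arm]{Arm} M. A. Armstrong, {\it The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968).

\bibitem[Bat]{Bat} V. Batyrev, {\it Dual polyhedra and mirror symmetry for Calabi-Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994).

\bibitem[BD]{BD} V. Batyrev, D. Dais, {\it Strong McKay correspondence, string-theoretic Hodge numbers and mirror symmetry}, Topology 35 (1996).

\bibitem[BK]{BK} V. Batyrev, M. Kreuzer, {\it Integral cohomology and mirror symmetry for Calabi-Yau 3-folds}, in Mirror Symmetry V, AMS/IP, 2006.

\bibitem[BF]{BF} G. Bini, F. F. Favale, {\it A closer look at mirrors and quotients of Calabi-Yau threefolds}, arXiv:1311.2737.

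\bibitem[CPS]{CPS} S.-K. Chiu, D. Platt, C. Spicer, {\it Nowhere-vanishing harmonic 1-forms on real loci of K3-fibred Calabi-Yau 3-folds}, arXiv:2606.31224.

\bibitem[Chv]{Chv} V. Chv\'atal, {\it On certain polytopes associated with graphs}, J. Combin. Theory Ser. B 18 (1975).

\bibitem[DPQB]{DPQB} M. R. Douglas, D. Platt, Y. Qi, R. Barbosa, {\it Harmonic 1-forms on real loci of Calabi-Yau manifolds}, arXiv:2405.19402.

\bibitem[GLZ]{GLZ} V. Guedj, C. H. Lu, A. Zeriahi, {\it Stability of solutions to complex Monge-Amp\`ere flows}, Ann. Inst. Fourier 68 (2018).

\bibitem[Joy]{Joy} D. Joyce, {\it Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem[JK]{JK} D. Joyce, S. Karigiannis, {\it A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi-Hanson spaces}, J. Differential Geom. 117 (2021); arXiv:1707.09325.

\bibitem[KOS]{KOS} F. Kohl, M. Olsen, R. Sanyal, {\it Unconditional reflexive polytopes}, Discrete Comput. Geom. 64 (2020).

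\bibitem[Li22]{Li22} Y. Li, {\it Strominger-Yau-Zaslow conjecture for Calabi-Yau hypersurfaces in the Fermat family}, Acta Math. 229 (2022).

\bibitem[Li24]{Li24} Y. Li, {\it Uniform Skoda integrability and Calabi-Yau degeneration}, Anal. PDE 17 (2024); arXiv:2006.16961.

\bibitem[Li26]{Li26} Y. Li, {\it Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.

\bibitem[Maj]{Maj} V. F. Majewski, {\it Spin(7)-orbifold resolutions}, arXiv:2509.16057.

\bibitem[OH]{OH} H. Ohsugi, T. Hibi, {\it Convex polytopes all of whose reverse lexicographic initial ideals are squarefree}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[Sav]{Sav} O. Savin, {\it Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem[SVW]{SVW} S. Sethi, C. Vafa, E. Witten, {\it Constraints on low-dimensional string compactifications}, Nuclear Phys. B 480 (1996).

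\bibitem[SV]{SV} S. Shatashvili, C. Vafa, {\it Superstrings and manifolds of exceptional holonomy}, Selecta Math. 1 (1995).

\end{thebibliography}

\end{document}
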